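\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[letterpaper,margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{The symmetric problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sy}{\mathscr{S}}
\newcommand{\Aa}{\mathscr{A}}
\newcommand{\Bb}{\mathscr{B}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Gaussian isoperimetry for symmetric sets]{The Gaussian isoperimetric problem for symmetric sets in every dimension}
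\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the least Gaussian perimeter of a centrally symmetric subset of $\R^n$ of given measure, for every $n$ and every measure. It is attained by a round cylinder or its complement, as conjectured, and the minimizer is unique up to these symmetries except possibly at finitely many volumes. In particular, the ball is optimal at measure $1/2$. The proof takes as an input Viana's theorem on isoperimetric regions in real projective spaces, whose high-dimensional limit covers the volumes outside an interval around $1/2$. Inside that interval the answer depends on $n$. There we combine two new results, which do not use Viana's theorem: a maximum principle for the perimeter of symmetric sets, and the computation of the symmetric Gaussian width of $\R^n$.
\end{abstract}

\maketitle
\tableofcontents

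\section{Introduction}

The main result of this paper is that, in every dimension, round cylinders and their complements minimize Gaussian perimeter among centrally symmetric sets of given Gaussian measure.

Let $\gamma$ be the measure on $\R^n$ with density $\varphi(x)=(2\pi)^{-n/2}e^{-|x|^2/2}$. For a set of locally finite perimeter, let $\Per(E)=\int_{\partial^*E}\varphi\,d\mathcal H^{n-1}$. Half-spaces minimize $\Per$ at fixed measure \cite{Borell,ST}, and Ehrhard \cite{Ehrhard} proved this by symmetrization. McCurdy and Yeh \cite{MY} showed that isotropic Gaussians are the only finite Sobolev weights on $\R^n$, $n\ge2$, for which his procedure never increases perimeter. Their proof starts from the fact that repeated symmetrization drives every set to a half-space. The same fact makes the method unsuitable for the following question, which goes back to Barthe \cite{Barthe}.

\begin{problem}
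Let $\Sy$ be the class of measurable sets $E\subset\R^n$ with $E=-E$, modulo null sets. For $0<v<1$, find
\[
I_n(v):=\min\{\Per(E):E\in\Sy,\ \gamma(E)=v\}.
\]
\end{problem}

The conjecture, stated in \cite[Conjecture 1.3]{Heilman1}, is that the minimizers are the cylinders $C^k_r=B^k_r\times\R^{n-k}$, $1\le k\le n$, and their complements. La Manna \cite{LaManna} proved that balls of radius less than $\sqrt{n+1}$ are local minimizers. Barchiesi and Julin \cite{BJ} showed that slabs are optimal for $v$ near $1$. Heilman \cite{Heilman1,Heilman2} classified minimizers under curvature assumptions, and proved that if $E\times\R$ is a minimizer then $E$ or its complement is convex. Barchiesi, Cagnetti and Julin \cite{BCJ} found a rearrangement for unconditional sets, and Milman \cite{Milman} used their work to settle the case $n=2$. A basic obstacle is that there are non-round critical points, already in the plane \cite{Chang}.

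\begin{definition}[Cylinder profiles]
For real $k\ge1$ and $r>0$, let
\[
p_k(r)=\frac{r^{k-1}e^{-r^2/2}}{2^{k/2-1}\Gamma(k/2)},\qquad m_k(r)=\int_0^rp_k(s)\,ds,\qquad J_k=p_k\circ m_k^{-1}.
\]
For integer $k$, the cylinder $C^k_r$ has measure $m_k(r)$ and perimeter $p_k(r)$. So $J_k(v)$ is the perimeter of the cylinder of rank $k$ and measure $v$.
\end{definition}

Since $I_n(v)=I_n(1-v)$, it is enough to consider $v\ge1/2$.

\begin{theorem}[Main Theorem]\label{t:main}
There is a sequence $1=v_0>v_1>v_2>\cdots>1/2$ such that for all $n\ge1$ and $v\in[1/2,1)$,
\[
I_n(v)=\min_{1\le k\le n}J_k(v)=
\begin{cases}
J_k(v)&\text{if }v_k\le v\le v_{k-1}\text{ and }1\le k<n,\\
J_n(v)&\text{if }1/2\le v\le v_{n-1}.
\end{cases}
\]
If $v\notin\{v_1,\dots,v_{n-1}\}$, then every minimizer is a rotation of the corresponding cylinder or, when $v=1/2$, the complement of the ball.
\end{theorem}

Numerically, $v_1\approx0.706$, $v_2\approx0.646$ and $v_3\approx0.618$. At $v=v_k$ with $k<n$, the cylinders of ranks $k$ and $k+1$ are both minimizers. We do not prove that there are no others at these volumes.

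For $v\ge v_{n-1}$ the answer does not change when the dimension is increased, and we obtain it from Viana's theorem on $\mathbb{RP}^{N}$ \cite{Viana} by letting $N\to\infty$. No such limit can give the answer near $v=1/2$, where adding dimensions strictly lowers the minimum. The heart of the paper is the following result, which covers that range.

\begin{theorem}[Optimality of the ball propagates]\label{t:ball}
Let $n\ge3$, and suppose that $I_n(v_*)=J_n(v_*)$ for some $v_*\in(1/2,1)$. Then $I_n=J_n$ on $[1/2,v_*]$. For $v\in[1/2,v_*)$ the only minimizers are the centered ball and, when $v=1/2$, its complement.
\end{theorem}

\begin{remark}[The role of Viana's theorem]\label{r:viana}
We use \cite{Viana} through its statement only, and only in Lemma \ref{l:limit}. The reader should know that we were unable to verify one step in the arXiv version of that paper, namely the case $\beta_0=0$ of its Lemma 4.2, and that we have not seen the journal version. We therefore keep the dependence explicit. Theorems \ref{t:ball} and \ref{t:width} and Lemmas \ref{l:order} and \ref{l:rigidity} are independent of \cite{Viana}. Without it, Section \ref{s:main} proves that Theorem \ref{t:main} follows from the dimension-free inequality of Lemma \ref{l:limit}. In particular, the conjectured inequality in any one dimension implies the conclusions of Theorem \ref{t:main} in all lower dimensions.
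\end{remark}

The proof of Theorem \ref{t:ball} has three steps. The first is a maximum principle (Lemma \ref{l:rigidity}): if a rescaling of $J_k$ touches the perimeter from below at a set $E$, on the decreasing part of $J_k$, then $E$ is a cylinder. Comparing profiles through the second variation goes back to Bavard and Pansu \cite{BP}, and we obtain convexity of $E$ by Heilman's argument \cite{Heilman2}, which adapts \cite{CM}. The new point is that the tube formula then forces $E$ to be round, so we never have to classify stable critical points.

A maximum principle needs information at both ends of an interval. It cannot be applied to $I_n$ directly, because nothing is known at $v=1/2$, where the conjectured profile has a corner. The second step removes the corner. We show that the symmetric sets with perimeter below $\omega_n:=\max J_n$ form two connected components, exchanged by complementation (Theorem \ref{t:width}). This is a min-max statement. Min-max theory for the Gaussian area was introduced by Ketover and Zhou \cite{KZ}, and our classification of the critical points follows \cite{Huisken,CM,Zhu}. For the analogous classification in $\mathbb{RP}^N$, see \cite{dCRR}.

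In the last step we minimize over one component only. There the comparison with $J_n$ continues past $v=1/2$, up to the maximum of $J_n$, where it holds for topological reasons. The minimizers are genuine local minimizers, so the maximum principle applies to them.

The paper is organized as follows. Section \ref{s:prelim} collects facts on cylinders and on local minimizers. Sections \ref{s:rigidity}, \ref{s:width} and \ref{s:ball} carry out the three steps, and Section \ref{s:main} proves Theorem \ref{t:main}. Appendix \hyperref[s:app]{A} shows that every rank $k$ is optimal among cylinders on some interval of volumes.

\section{Definitions and preliminaries}\label{s:prelim}

We give $\Sy$ the metric $\gamma(E\Delta F)$. Perimeter is lower semicontinuous, and the sets
\[
\Sy_w:=\{E\in\Sy:\Per(E)\le w\}
\]
are compact. We have $\Sy_0=\{\emptyset,\R^n\}$. See \cite{Maggi} for these facts and for the inequality
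\begin{equation}\label{e:submod}
\Per(E\cap F)+\Per(E\cup F)\le\Per(E)+\Per(F).
\end{equation}

\subsection{Round cylinders}

Let $v=m_k(r)$ and $\ell=r-(k-1)/r$. Direct computation gives
\begin{equation}\label{e:ode}
J_k'(v)=-\ell,\qquad -J_k(v)J_k''(v)=1+\frac{k-1}{r^2}=2-\frac\ell r .
\end{equation}
Hence $J_k$ is strictly concave, with maximum $\omega_k$ at $\mu_k:=m_k(\sqrt{k-1})$. With $\Lambda(t)=t-\log(1+t)$ we also have
\begin{equation}\label{e:tail}
\frac{1-v}{J_k(v)}=\int_0^\infty\frac{p_k(r+s)}{p_k(r)}\,ds=\int_0^\infty e^{-(k-1)\Lambda(s/r)}e^{-\ell s-s^2/2}\,ds .
\end{equation}
The next lemma is proved in Appendix \hyperref[s:app]{A}.

\begin{lemma}\label{l:order}
For integers $k\ge1$ the following hold.
\begin{enumerate}
\item $\mu_k<1/2$, and $J_k(v)<J_k(1-v)$ for $1/2<v<1$.
\item $\omega_k$ is strictly decreasing, and $\sqrt{2\pi}\,\omega_1=2$.
\item There are numbers $1>v_1>v_2>\cdots>1/2$ such that $J_{k+1}(v)-J_k(v)$ has the sign of $v-v_k$ on $[1/2,1)$.
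\end{enumerate}
\end{lemma}

\subsection{Critical sets}

From here through Section \ref{s:ball} we assume $n\ge3$. Let $E\in\Sy$ with $0<\Per(E)<\infty$. Let $\Sigma$ be the part of $\operatorname{spt}|D\chi_E|$ that is locally a smooth embedded hypersurface, and let $\Z$ be the rest. On $\Sigma$ we write $\nu$ for the outer normal and set
\[
A=\nabla\nu,\qquad H=\tr A,\qquad h=x\cdot\nu,\qquad \sigma=\varphi\,\mathcal H^{n-1}|_\Sigma .
\]
Since $\nu$ is odd, $0\notin\Sigma$, and $H$, $h$ and $|A|$ are even. A \emph{test function} is a Lipschitz function with compact support in $\Sigma$. Define
\[
L=\Delta-x\cdot\nabla+|A|^2+1,\qquad Q(f)=\int_\Sigma\big((|A|^2+1)f^2-|\nabla f|^2\big)\,d\sigma .
\]
If $H-h$ equals a constant $\lambda$, the Codazzi equations and Simons' identity give (see \cite{CM,Heilman1})
\begin{equation}\label{e:simons}
Lh=2h+\lambda,\qquad LA=2A+\lambda A^2 .
\end{equation}
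Each even $f\in C_c^\infty(\Sigma)$ is the normal speed of the flow $\Phi_t$ of an odd vector field supported away from $\Z$. For this flow, $\gamma(\Phi_tE)=\gamma(E)+t\int f\,d\sigma+O(t^2)$ and
\begin{equation}\label{e:second}
\Per(\Phi_tE)-\lambda\gamma(\Phi_tE)=\Per(E)-\lambda\gamma(E)-\tfrac12t^2Q(f)+o(t^2).
\end{equation}
We say that $E$ has \emph{even index at most one} if $Q$ is not positive definite on any two-dimensional space of even test functions.

\begin{lemma}\label{l:localstab}
If $E$ has even index at most one, then each $x\in\Z$ is the center of a ball such that $Q(f)\le0$ for all test functions $f$ supported in that ball.
\end{lemma}

\begin{proof}
The even function $\tilde f(y)=(f(y)^2+f(-y)^2)^{1/2}$ satisfies $Q(\tilde f)\ge2Q(f)$. Suppose the lemma fails at $x$. Choose $f_1$ with $Q(f_1)>0$, and then $f_2$ with $Q(f_2)>0$ supported in a ball about $x$ that misses $\operatorname{spt}\tilde f_1$. Then $\tilde f_1$ and $\tilde f_2$ have disjoint supports, a contradiction.
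\end{proof}

\begin{definition}\label{d:lambda}
We call $E$ a \emph{$\lambda$-set} if
\begin{enumerate}
\item $H-h=\lambda$ on $\Sigma$, and $E$ has even index at most one;
\item $\dim_{\mathcal H}\Z\le n-8$, and $\mathcal H^{n-1}(\Sigma\cap B_\rho(x))\le C\rho^{n-1}$ for $\rho\le1$, locally uniformly in $x$;
\item at each $x\in\Z$ there is a tangent cone of multiplicity one, with singular set of dimension at most $n-8$, to whose regular part the rescalings of $\Sigma$ converge smoothly.
\end{enumerate}
\end{definition}

\begin{remark}\label{r:smooth}
If $E$ is a $\lambda$-set and $|A|$ is bounded on bounded sets, then $\Z=\emptyset$. Indeed, the cone in (3) then has flat regular part, so it is a union of hyperplanes. It is a single hyperplane because its singular set is small, and Allard's theorem \cite{Allard} applies.
\end{remark}

\begin{lemma}[Cutoffs]\label{l:cutoff}
Let $E$ be a $\lambda$-set. There are even test functions $0\le\eta_j\le1$ with $\eta_j\to1$ pointwise on $\Sigma$ and $\int g^2|\nabla\eta_j|^2d\sigma\to0$ for every $g\in L^2(\sigma)$ with $|g|\le1+|A|+|x|$.
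\end{lemma}

\begin{proof}
Fix $R$ and cover $\Z\cap\overline{B}_{2R}$ by a finite symmetric family of balls $B_{\rho_i}(x_i)$, centered on that set, with $\sum\rho_i^{n-5}$ small. Let $\zeta$ be the minimum of the standard cutoffs that vanish on $B_{\rho_i}(x_i)$ and equal $1$ outside $B_{2\rho_i}(x_i)$. Then $\int|\nabla\zeta|^2d\sigma\le C\sum\rho_i^{n-3}$ is small. Inserting $\zeta$ times a bump function into Lemma \ref{l:localstab}, and refining the cover, we get $\int_{B_\rho(x)}|A|^2d\sigma\le C\rho^{n-3}$ for $x\in\Z\cap\overline B_R$ and small $\rho$. This holds for every $R$, so
\[
\int(1+|A|+|x|)^2|\nabla\zeta|^2d\sigma\le C_R\sum\rho_i^{n-5}.
\]
Multiply $\zeta$ by a $1$-Lipschitz radial cutoff between $B_R$ and $B_{2R}$. Let $R\to\infty$, choosing the covers sufficiently fine.
\end{proof}

In particular, $Q(\eta_j)>0$ for large $j$.

\subsection{Local minimizers}

\begin{lemma}\label{l:local}
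Let $E\in\Sy$ have finite perimeter and $v=\gamma(E)\in(0,1)$, and let $\Psi$ be $C^{1,1}$ near $v$. Suppose that $E$ is a local minimizer of $\Per(F)-\Psi(\gamma(F))$ in $\Sy$. Then $E$ is a $\lambda$-set with $\lambda=\Psi'(v)$, and $\Psi$ is not constant on any interval $(v-\varepsilon,v]$. If $\Psi$ is $C^2$, then for all even test functions $f$,
\begin{equation}\label{e:stab}
Q(f)\le-\Psi''(v)\Big(\int f\,d\sigma\Big)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be any set, not necessarily symmetric, with $\gamma(E\Delta F)$ small. The sets $F\cap(-F)$ and $F\cup(-F)$ are symmetric and within $2\gamma(E\Delta F)$ of $E$. Comparing $E$ with both and using \eqref{e:submod} gives $\Per(E)\le\Per(F)+C\gamma(E\Delta F)$. So $E$ is locally an almost minimizer of Euclidean perimeter, also at the origin. The regularity theory \cite{Tamanini,Maggi} gives (2) and (3) of Definition \ref{d:lambda}.

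Since $H-h$ is even, the first variation gives $H-h=\Psi'(v)$. By \eqref{e:second}, $Q(f)\le C(\int f\,d\sigma)^2$ for even $f$, and \eqref{e:stab} holds when $\Psi$ is $C^2$. Finally, suppose $\Psi$ is constant to the left of $v$, so that $\lambda=0$. Flowing inward with a smooth even speed $f\ge0$ such that $Q(f)>0$ lowers both measure and perimeter. This contradicts minimality.
\end{proof}

In particular, $\emptyset$ and $\R^n$ are the only local minimizers of $\Per$ in $\Sy$ with finite perimeter.

\section{Only cylinders touch a cylinder profile}\label{s:rigidity}

The main result of this section is the following maximum principle. We write $\av{f}=\int f\,d\sigma/\Per(E)$.

\begin{lemma}\label{l:rigidity}
Let $k\ge1$ be an integer, let $\theta>0$, and set
\[
\Psi(v)=\theta J_k\Big(1-\frac{1-v}{\theta}\Big).
\]
Suppose that $E\in\Sy$ and $\tilde v:=1-(1-\gamma(E))/\theta$ lies in $(\mu_k,1)$. Suppose also that $\Per(E)=\Psi(\gamma(E))$, and that $\Per(F)\ge\Psi(\gamma(F))$ for all $F\in\Sy$ near $E$. Then $\theta=1$ and $E$ is a rotation of a cylinder $C^k_r$.
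\end{lemma}

\begin{proof}
Let $r=m_k^{-1}(\tilde v)$ and $\ell=r-(k-1)/r>0$. The rescaling does not change $\Psi'$ or $\Psi\Psi''$. So by \eqref{e:ode} and Lemma \ref{l:local}, $E$ is a $\lambda$-set with $\lambda=-\ell$, and
\begin{equation}\label{e:c}
Q(f)\le c\Per(E)\av{f}^2\le c\int f^2d\sigma,\qquad c:=2-\frac{\ell}{r}<2,
\end{equation}
for even test functions $f$. Taking $f=\eta_j$ and using Fatou's lemma, we get
\begin{equation}\label{e:A2}
\av{|A|^2}\le c-1=\frac{k-1}{r^2}.
\end{equation}

\noindent{\bf Step 1}: We show that $E$ is convex and smooth. Write $A=A^+-A^-$ for the decomposition into positive and negative parts, and let $f=|A^-|$. The map $A\mapsto-A^-$ is the nearest point projection onto a convex cone. Hence $-\nabla A\cdot\nabla A^-\ge|\nabla A^-|^2\ge|\nabla f|^2$ almost everywhere. Testing the equation for $A$ in \eqref{e:simons} with $-\eta_j^2A^-$ gives
\[
\int\big(|\nabla(\eta_jf)|^2-f^2|\nabla\eta_j|^2\big)d\sigma\le\int\eta_j^2\big((|A|^2-1)f^2-\ell\tr(A^-)^3\big)d\sigma .
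\]
Thus $Q(\eta_jf)\ge2\int\eta_j^2f^2d\sigma-\int f^2|\nabla\eta_j|^2d\sigma$. The last term tends to $0$ by \eqref{e:A2} and Lemma \ref{l:cutoff}. Since $c<2$, \eqref{e:c} forces $f=0$.

So $A\ge0$ and $|A|\le H=h-\ell\le|x|$. By Remark \ref{r:smooth}, $\partial E$ is smooth. Each component of the open set $E$ is locally convex, and hence convex. Each contains the origin, because $h\ge\ell>0$ on its boundary. So $E$ is convex.

\noindent{\bf Step 2}: We bound $\av H$. Since $E$ is convex, $h\in L^2(\sigma)$. By \eqref{e:simons},
\[
Q(\eta_jh)=\int\eta_j^2h(2h-\ell)\,d\sigma-\int h^2|\nabla\eta_j|^2d\sigma .
\]
Now \eqref{e:c} gives $2\av{h^2}-\ell\av h\le(2-\ell/r)\av h^2$. As $\av{h^2}\ge\av h^2>0$, we obtain $\av h\le r$. That is,
\begin{equation}\label{e:H}
\av H\le\frac{k-1}{r}.
\end{equation}
If $k=1$, then $A=0$ and $h=r$, so $E$ is the slab $C^1_r$ up to rotation. Assume from now on that $k\ge2$.

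\noindent{\bf Step 3}: We compute the measure of the complement. Let $\kappa_i\ge0$ be the principal curvatures. The map $(x,s)\mapsto x+s\nu$ is a diffeomorphism from $\Sigma\times(0,\infty)$ onto $\R^n\setminus\overline E$, with Jacobian $\prod(1+s\kappa_i)$. Since $h=\ell+\sum\kappa_i$,
\begin{equation}\label{e:tube}
\frac{1-\gamma(E)}{\Per(E)}=\int_0^\infty\Big\langle e^{-\sum_i\Lambda(s\kappa_i)}\Big\rangle\,e^{-\ell s-s^2/2}\,ds .
\end{equation}
Fix $s>0$. The function
\[
t\mapsto\frac{\Lambda(st)}{t}=\int_0^s\frac{\tau t}{1+\tau t}\,d\tau
\]
is increasing and strictly concave, and it vanishes at $0$. So its tangent line $a+bt$ at $t=1/r$ has $a,b>0$. Moreover $\Lambda(st)\le at+bt^2$ for $t\ge0$, with equality only at $t=0$ and $t=1/r$. By \eqref{e:A2} and \eqref{e:H},
\begin{equation}\label{e:jensen}
\Big\langle\sum_i\Lambda(s\kappa_i)\Big\rangle\le a\av H+b\av{|A|^2}\le(k-1)\Lambda(s/r).
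\end{equation}
By Jensen's inequality, the right side of \eqref{e:tube} is therefore at least the right side of \eqref{e:tail}, which is $(1-\tilde v)/J_k(\tilde v)$. By hypothesis, the left side of \eqref{e:tube} equals this number. So equality holds in \eqref{e:jensen}. Every $\kappa_i$ is $0$ or $1/r$, and exactly $k-1$ of them are nonzero. A complete hypersurface with these constant curvatures is a round cylinder, and it is centered because $E$ is symmetric. Finally, $\theta=\Per(E)/J_k(\tilde v)=1$.
\end{proof}

\section{The ball realizes the symmetric width}\label{s:width}

The main result of this section is the following theorem.

\begin{theorem}\label{t:width}
Let $n\ge3$ and $0\le w<\omega_n$. Then $\Sy_w$ has exactly two connected components, $\Aa_w\ni\emptyset$ and $\Bb_w\ni\R^n$. Complementation exchanges them.
\end{theorem}

The centered balls join $\emptyset$ to $\R^n$ in $\Sy_{\omega_n}$, so the range of $w$ is sharp. We first bound the perimeter of the possible mountain passes.

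\begin{lemma}\label{l:shrinker}
If $E$ is a $0$-set, then $\Per(E)\ge\omega_n$.
\end{lemma}

\begin{proof}
The first variation along fields $\zeta(|x|)x$ shows that $\sigma$ has finite moments of all orders.

\noindent{\bf Step 1}: Suppose $h\not\equiv0$. Since $Lh=2h$, we have $Q(\eta_jh^\pm)\to2\int(h^\pm)^2d\sigma$. The functions $\eta_jh^+$ and $\eta_jh^-$ are $Q$-orthogonal, so the index bound forces $h^+$ or $h^-$ to vanish. Passing to the complement if necessary, we may assume $h\ge0$. The quotient $\Sigma/\pm$ is connected, since otherwise the restrictions of $\eta_j$ to two of its parts would violate the index bound. So $h>0$ by the strong maximum principle.

A positive solution of $Lh=2h$ gives $Q(f)\le2\int f^2d\sigma$ for all test functions. Hence $|A|\in L^2(\sigma)$. By \eqref{e:simons}, $\operatorname{div}(\varphi h^2\nabla(A/h))=0$. Testing this with $\eta_j^2A/h$ gives
\[
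\int\eta_j^2h^2|\nabla(A/h)|^2d\sigma\le4\int|A|^2|\nabla\eta_j|^2d\sigma\to0 .
\]
So $|A|$ is a constant multiple of $h$, and $\Z=\emptyset$ by Remark \ref{r:smooth}. Now each component of $\Sigma$ is a smooth properly embedded self-shrinker with $H>0$. It has polynomial volume growth \cite{DX}, so it is a round cylinder \cite[Theorem 0.17]{CM}. Its Gaussian area is $\omega_k$ for some $k\le n$, and $\omega_k\ge\omega_n$.

\noindent{\bf Step 2}: Suppose $h\equiv0$. Then $\Sigma$ is a minimal cone and $0\in\Z$. So $n\ge8$, and $A\not\equiv0$ by Remark \ref{r:smooth}. On a cone, the Codazzi equations give $|\nabla A|^2-|\nabla|A||^2\ge2|A|^2/|x|^2$. Testing $LA=2A$ with $\phi^2A$, we obtain
\begin{equation}\label{e:cone}
Q(\phi|A|)\ge\int\Big(2\phi^2-|\nabla\phi|^2+\frac{2\phi^2}{|x|^2}\Big)|A|^2d\sigma
\end{equation}
for test functions $\phi$. The measure $|A|^2\sigma$ is locally finite by the proof of Lemma \ref{l:cutoff}. By homogeneity, its image under $x\mapsto|x|$ is a multiple of $p_{n-3}(\rho)\,d\rho$.

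The function $u=\rho^2-(n-3)$ solves $(p_{n-3}u')'=-2p_{n-3}u$. So the first two terms in \eqref{e:cone} cancel for $\phi=u^\pm(|x|)$. Cutting off as in Lemma \ref{l:cutoff}, we get two $Q$-orthogonal even test functions with $Q>0$. So this case does not occur.
\end{proof}

We also need some facts about varifolds. For an $(n-1)$-varifold $V$, let $\M(V)=\int\varphi\,d\|V\|$. This is its mass in the metric $\varphi^{2/(n-1)}dx^2$. Suppose $V$ is stationary for $\M$ and $\M(V)<\infty$. Then $\varphi\|V\|$ has finite moments, as above. The Gaussian densities of $V$ at other centers and smaller scales are at most the one at the origin and unit scale. This is \cite[Lemma 7.10]{CM}, whose proof uses only the first variation formula; see also \cite{KZ}. Consequently,
\begin{equation}\label{e:density}
\|V\|(B_\rho(x))\le C\rho^{n-1}\quad(\rho\le1),\qquad \Theta(V,x)\le\sqrt{2\pi}\,\M(V).
\end{equation}
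By Lemma \ref{l:order}, all densities are less than $2$ if $\M(V)\le\omega_n$. Note also that a symmetric varifold which is stationary for odd vector fields is stationary.

\subsection{Proof of Theorem \ref{t:width}}

{\bf Step 1}: We set up the min-max problem. On a nonempty clopen subset of $\Sy_w$, the perimeter attains its minimum at a local minimizer in $\Sy$. By Lemma \ref{l:local}, the subset contains $\emptyset$ or $\R^n$. So $\Sy_w$ is either connected or has exactly two components, $\Aa_w\ni\emptyset$ and $\Bb_w\ni\R^n$. In the second case complementation exchanges them, and the same alternative holds for all smaller $w$.

Let $W=\inf\{w:\Sy_w\text{ is connected}\}$, and suppose for a contradiction that $W<\omega_n$. The set $\Sy_W$ is a nested intersection of compact connected sets, so it is connected. In particular $W>0$. Let $\Aa=\bigcup_{w<W}\Aa_w$ and $\Bb=\bigcup_{w<W}\Bb_w$. These classes are disjoint, and they have the following property:
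\begin{itemize}
\item[$(*)$] each class is preserved along continuous paths, and under limits of sequences, on which $\sup\Per<W$.
\end{itemize}
A set of perimeter $W$ is not a local minimizer, so $\Sy_W=\overline{\Aa}\cup\overline{\Bb}$. By connectedness, there is a set $E\in\overline\Aa\cap\overline\Bb$. In Steps 2 and 3 we show that $\Per(E)=W$.

\noindent{\bf Step 2}: Suppose that $F_j\in\Bb$ converge to some $F\in\Aa$, and that the varifolds $V_j=|\partial^*F_j|$ converge to $V$. By $(*)$, $\Per(F_j)\to W$. We claim that $\M(V)=W$, that $V$ is stationary, and that $\|V\|$ is homogeneous of degree $n-1$ under dilations.

For $t\ge0$ we have
\[
\Per(e^tF_j)\le\int e^{(n-1-|x|^2)t}\varphi\,d\|V_j\| .
\]
The right side is convex in $t$ and less than $W$ at $t=0$. If $\M(V)<W$, it is also bounded below $W$ at any small fixed $t_0>0$, for large $j$. Then $(*)$ gives $e^{t_0}F\in\Bb$. But $\Per(e^tF)\le e^{(n-1)t}\Per(F)$, so $e^{t_0}F\in\Aa$ for small $t_0$. Hence $\M(V)=W$.

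Let $\Phi_t$ be the flow of an odd compactly supported field. The functions $g_j(t)=\Per(\Phi_tF_j)$ converge locally in $C^2$ to $g(t)=\M((\Phi_t)_\#V)$. Suppose that $g'(0)\ne0$, or that $g'(0)=0$ and $g''(0)<0$. Pass to a subsequence and reverse the field if necessary, so that $g_j'(0)\le0$. For small $t_0$ and large $j$, $g_j$ is then non-increasing on $[0,t_0]$, and $g(t_0)<W$. So $\Phi_{t_0}F\in\Bb$, while $\Phi_{t_0}F\in\Aa$ for small $t_0$. This is a contradiction. Thus $V$ is stationary and $g''(0)\ge0$.

Since the moments are finite, we may approximate the dilation field $x$ by compactly supported fields. This gives
\[
0\le\int\big((n-1-|x|^2)^2-2|x|^2\big)\varphi\,d\|V\|=-2\int|x^\perp|^2\varphi\,dV .
\]
The equality is the first variation formula for the field $(n-1-|x|^2)x$. So $x$ is tangent to $V$. The first variation formula for $\phi x/\varphi$ now reads $\int((n-1)\phi+x\cdot\nabla\phi)\,d\|V\|=0$, which is the homogeneity.

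\noindent{\bf Step 3}: Suppose $\Per(E)<W$. By symmetry we may assume $E\in\Aa$. Take $F_j\in\Bb$ with $F_j\to E$ and $|\partial^*F_j|\to V$. We use a replacement, in the spirit of Pitts \cite{Pitts}. For small $\rho$, let $F_j'$ minimize perimeter among the sets in $\Bb$ that agree with $F_j$ outside $B_\rho(0)$. Along a subsequence, $F_j'\to E'$ and $|\partial^*F'_j|\to V'$. We have $E'=E$ outside $B_\rho(0)$, and by Step 2 and \eqref{e:density},
\[
\Per(E')\le\Per(E)+\|V\|(\overline B_{2\rho}(0))\le\Per(E)+C\rho^{n-1}.
\]
For $w=(\Per(E)+W)/2$, the compact sets $\Aa_w$ and $\Bb_w$ are a positive distance apart. So $E'\in\Aa$ if $\rho$ is small, and Step 2 applies to $V'$.

By $(*)$, each $|\partial^*F_j'|$ is stationary in $B_\rho(0)$. By Allard's compactness theorem \cite{Allard}, $V'$ is integral there. By \eqref{e:density}, its density is $1$ almost everywhere in $B_\rho(0)$. Near a point of density $1$, Allard's regularity theorem shows that the $\partial F_j'$ are single graphs converging in $C^1$. Hence $\|V'\|=|D\chi_{E'}|$ in $B_\rho(0)$.

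The support of $\|V'\|$ is a cone of Lebesgue measure zero, and $\chi_{E'}$ is locally constant off it. So $E'$ is a cone. By homogeneity, $\|V'\|=|D\chi_{E'}|$ in all of $\R^n$. Then $\Per(E')=\M(V')=W$, which contradicts $E'\in\Aa$.

\noindent{\bf Step 4}: We now know that $\Per(E)=W$, and we show that $E$ is a $0$-set. Take $F_j\in\Aa$ and $G_j\in\Bb$ converging to $E$. Their perimeters converge to $\Per(E)$, so by Reshetnyak's theorem both sequences of varifolds converge to $|\partial^*E|$. If this varifold were not stationary, the argument of Step 2 would give $\Phi_{t_0}E\in\Aa\cap\Bb$. So it is stationary, with densities less than $2$.

Suppose the even index is at least two. Then there is a smooth family of odd diffeomorphisms $\Phi_z$, $z\in\R^2$, with $\Phi_0=\mathrm{id}$, such that $z\mapsto\Per(\Phi_zE)$ has a nondegenerate maximum at $0$. For small $\varepsilon$ and large $j$, the function $z\mapsto\Per(\Phi_zF_j)$ is concave on $\{|z|\le\varepsilon\}$. So it is non-increasing along some radius. By $(*)$, there is a point $z$ with $|z|=\varepsilon$ and $\Phi_zE\in\Aa$. Likewise, there is a point $z'$ with $|z'|=\varepsilon$ and $\Phi_{z'}E\in\Bb$. The circle $|z|=\varepsilon$ joins these sets with $\sup\Per<W$, contradicting $(*)$.

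It remains to prove regularity. By Lemma \ref{l:localstab}, $\Sigma$ is stable near each point of $\Z$. Wickramasekera's theorem \cite{Wick} states that a stationary integral varifold of codimension one with stable regular part has a singular set of dimension at most $n-8$, unless near some point it consists of three or more $C^{1,\alpha}$ sheets meeting along a common boundary. In such a configuration $E$ and its complement would alternate between the sheets. There would be at least four sheets, and the density would be at least $2$. So (2) of Definition \ref{d:lambda} holds. Property (3) follows from the compactness theorem of Schoen and Simon \cite{SS} and the density bound.

Thus $E$ is a $0$-set with $\Per(E)<\omega_n$, contradicting Lemma \ref{l:shrinker}. \qed

\section{Proof of Theorem \ref{t:ball}}\label{s:ball}

Let $\Bb=\bigcup_{w<\omega_n}\Bb_w$. Define $\bar J=\omega_n$ on $(-\infty,\mu_n]$ and $\bar J=J_n$ on $[\mu_n,1]$. This function is concave, non-increasing and locally $C^{1,1}$ on $(-\infty,1)$, and $\bar J(1)=0$.

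\noindent{\bf Step 1}: We claim that
\begin{equation}\label{e:component}
\Per(F)\ge\bar J(\gamma(F))\qquad\text{for all }F\in\Bb\text{ with }\gamma(F)\le v_* .
\end{equation}
For $0<\theta\le1$ and $0\le v\le v_*$, let
\[
\Psi_\theta(v)=\theta\bar J\Big(1-\frac{1-v}\theta\Big),\qquad\Psi_0=0 .
\]
Then $\Psi_\theta(v)$ is continuous in $(\theta,v)$ and at most $\theta\omega_n$. By concavity it is strictly increasing in $\theta$.

Suppose that \eqref{e:component} fails. Then for some $\theta<1$ there is a set $E\in\Bb$ with $\gamma(E)\le v_*$ and $\Per(E)\le\Psi_\theta(\gamma(E))$. Such sets lie in the compact set $\Bb_{\theta\omega_n}$, so we may choose the pair $(\theta,E)$ with $\theta$ least. Since $\emptyset\notin\Bb$ by Theorem \ref{t:width}, we have $\Per(E)>0$. Hence $\theta>0$ and $\Per(E)=\Psi_\theta(\gamma(E))$. The hypothesis $I_n(v_*)=\Psi_1(v_*)$ shows that $\gamma(E)<v_*$.

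Let $F\in\Sy$ be close to $E$. If $\Per(F)<\Psi_\theta(\gamma(F))$, then $F\in\Sy_{\theta\omega_n}$. Since $\Bb_{\theta\omega_n}$ is open in that set, $F\in\Bb$, and this contradicts the choice of $\theta$. So $E$ is a local minimizer of $\Per(F)-\Psi_\theta(\gamma(F))$ in $\Sy$.

By Lemma \ref{l:local}, $\Psi_\theta$ is not constant to the left of $\gamma(E)$. This means that $1-(1-\gamma(E))/\theta>\mu_n$. Lemma \ref{l:rigidity} now gives $\theta=1$, a contradiction.

\noindent{\bf Step 2}: Let $E$ be a minimizer of measure $v\in[1/2,v_*)$. Since $\mu_n<1/2$, we have $\Per(E)\le J_n(v)<\omega_n$. By Theorem \ref{t:width}, either $E$ or its complement lies in $\Bb$. If $v>1/2$ it cannot be the complement, since \eqref{e:component} would give $\Per(E)\ge\bar J(1-v)>J_n(v)$. If $v=1/2$, we replace $E$ by its complement if necessary. So $E\in\Bb$, and \eqref{e:component} gives $\Per(E)=J_n(v)$.

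As in Step 1, a set $F\in\Sy$ near $E$ with $\Per(F)<J_n(\gamma(F))$ would lie in $\Bb$ and violate \eqref{e:component}. So Lemma \ref{l:rigidity} applies with $\theta=1$, and $E$ is a centered ball. \qed

\section{Proof of Theorem \ref{t:main}}\label{s:main}

We use the following result, stated on the double cover of projective space.

\begin{theorem}[{\cite[Corollary 1.3]{Viana}}]\label{t:viana}
Among antipodally symmetric subsets of the round sphere $\mathbb S^{N-1}$ with given volume, the least perimeter is attained by a tube $\{x_1^2+\dots+x_k^2<a\}$ with $1\le k\le N-1$.
\end{theorem}

We pass to Gauss space by the classical limit used in \cite{Borell,ST}.

\begin{lemma}\label{l:limit}
For all $n\ge1$ and $1/2\le v<1$, we have $I_n(v)\ge\inf_{k\in\mathbb N}J_k(v)$.
\end{lemma}

\begin{proof}
Let $E\in\Sy$ have measure $v$ and finite perimeter. Equip the sphere of radius $\sqrt N$ in $\R^N$ with its probability measure, and let $E_N$ be the preimage of $E$ under the projection to $\R^n$. The projected measure has a density $\varphi_N\le C_n\varphi$, and $\varphi_N\to\varphi$ pointwise. The projection is $1$-Lipschitz. So the measure of $E_N$ tends to $v$, and its normalized perimeter is at most $\int_{\partial^*E}\varphi_N\,d\mathcal H^{n-1}\to\Per(E)$.

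By Theorem \ref{t:viana}, that perimeter is at least the perimeter of a tube of the same measure. Taking complements, we may assume that $k=k(N)\le N/2$. Along a subsequence, the measures of the tubes then tend to some $v'\in\{v,1-v\}$. The distance to the core of the tube has a log-concave density
\[
q_N(t)\propto\sin^{k-1}(t/\sqrt N)\cos^{N-k-1}(t/\sqrt N),
\]
and the tube of radius $t$ has normalized perimeter $q_N(t)$.

If $k$ is constant along a subsequence, then $q_N\to p_k$ and the perimeters tend to $J_k(v')$. If $k\to\infty$, then $(\log q_N)''\to-2$ uniformly within any fixed distance of the mode. So the recentered densities converge locally uniformly to $\pi^{-1/2}e^{-t^2}$. The same is true of $p_j$ as $j\to\infty$, so the perimeters tend to $\lim_jJ_j(v')$. In both cases Lemma \ref{l:order}(1) finishes the proof.
\end{proof}

We now prove Theorem \ref{t:main}. The case $n=1$ is elementary \cite[Appendix A]{BCJ}. The case $n=2$ follows from Lemma \ref{l:order} and Milman's theorem \cite{Milman} that every planar minimizer is a disk, a strip or a complement of one. Let $n\ge3$.

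By Lemma \ref{l:order}(3), $\inf_jJ_j=J_k$ on $[v_k,v_{k-1}]$. For $k\le n$, Lemma \ref{l:limit} and the cylinders of rank $k$ show that $I_n=J_k$ on that interval. If $E$ is a minimizer with $v_k<\gamma(E)<v_{k-1}$, then Lemma \ref{l:rigidity} applies with $\theta=1$, and $E$ is a cylinder of rank $k$.

In particular $I_n(v_{n-1})=J_n(v_{n-1})$. Theorem \ref{t:ball} with $v_*=v_{n-1}$ covers the remaining volumes. \qed

\section{Appendix A: Ordering the cylinders}\label{s:app}

In this section we prove Lemma \ref{l:order}. Let $\psi$ be the digamma function, and for real $k>1$ set
\[
\alpha_k=\tfrac12\big(\log2+\psi(k/2)\big),\qquad\delta_k=2\alpha_k-\log(k-1).
\]
Then $\partial_k\log p_k(r)=\log r-\alpha_k$. The classical bounds $0<\psi(x+\frac12)-\log x<1/(24x^2)$ give
\begin{equation}\label{e:delta}
0<\delta_k<\frac1{6(k-1)^2}.
\end{equation}

\subsection{Proof of parts (1) and (2)}

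For $a>0$, the function
\[
s\mapsto\log\frac{p_k(a+s)}{p_k(a-s)}=(k-1)\log\frac{a+s}{a-s}-2as
\]
is convex on $[0,a)$ and vanishes at $0$. So if it is nonnegative at some $s_0>0$, it stays nonnegative, and $1-m_k(a+s_0)>m_k(a-s_0)$. Choosing $a+s_0=m_k^{-1}(v)$ and $a-s_0=m_k^{-1}(1-v)$ shows that $J_k(v)<J_k(1-v)$ for $v>1/2$. For $a=\sqrt{k-1}>0$ the function is positive on $(0,a)$, so $\mu_k<1/2$. Also $\mu_1=0$. Finally, $\partial_k\log\omega_k=-\delta_k/2<0$, and $\omega_1=\sqrt{2/\pi}$.

\subsection{Proof of part (3)}

{\bf Step 1}: Consider $q=J_{k+1}/J_k$ on $[1/2,1)$. Let $r_k<r_{k+1}$ and $\ell_k,\ell_{k+1}>0$ be the quantities in \eqref{e:ode}. At a critical point with $q\le1$ we have $\ell_{k+1}=q\ell_k\le\ell_k$, so
\[
\frac{q''}{q}=\frac{2-\ell_k/r_k}{J_k^2}-\frac{2-\ell_{k+1}/r_{k+1}}{J_{k+1}^2}<0 .
\]
Thus $q$ has no interior local minimum with value at most $1$. The difference $r_{k+1}-r_k$ is positive and tends to $0$ as $v\to1$. Its derivative is $1/J_{k+1}-1/J_k$, so $q>1$ at points arbitrarily close to $1$. Hence $q(v')\ge1$ implies $q>1$ on $(v',1)$.

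It therefore suffices to find, for each integer $k\ge2$, a volume $w_k>1/2$ with
\begin{equation}\label{e:wk}
J_k(w_k)<\min\{J_{k-1}(w_k),J_{k+1}(w_k)\}.
\end{equation}
Indeed, the crossing points $v_k$ then exist and satisfy $v_k<w_k<v_{k-1}$. For $k\le5$, \eqref{e:wk} is a direct evaluation:
\[
\begin{array}{c|c|ccc}
k&w_k&J_{k-1}(w_k)&J_k(w_k)&J_{k+1}(w_k)\\\hline
2&0.680&0.48662&0.48307&0.48467\\
3&0.630&0.52175&0.52088&0.52124\\
4&0.610&0.53315&0.53292&0.53311\\
5&0.594&0.54134&0.54121&0.54128
\end{array}
\]

\noindent{\bf Step 2}: Now let $k\ge5$ be real. The derivative of $r=m_k^{-1}(v)$ in $k$, viewed as a function of $r$, is
\[
u(r)=\frac1{p_k(r)}\int_r^\infty(\log s-\alpha_k)p_k(s)\,ds>0 .
\]
It satisfies $u'=\ell u-(\log r-\alpha_k)=-\partial_k\log J_k(v)$. We have $u'(\sqrt{k-1})>0$ and $u(\infty)=0$, so $u'$ has a zero $r>\sqrt{k-1}$. At any such zero, put
\[
b=r^2,\qquad d=b-k>-1,\qquad M=2k-1+d,\qquad\beta=r/u,
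\]
so that $u''=(M/\beta-1)/r$. We will prove that
\begin{equation}\label{e:claims}
d\ge0,\qquad\beta>M,\qquad\partial_k^2J_k(v)>0 .
\end{equation}
Granting this, the zero is unique and nondegenerate. Let $w_k$ be the corresponding volume. Then $\partial_kJ_k(v)$ has the sign of $v-w_k$ on $(\mu_k,1)$, and $w_k$ is strictly decreasing in $k$ by the implicit function theorem. Also $w_k\ge m_k(\sqrt k)>1/2$, since the median of a gamma law is below its mean. This gives \eqref{e:wk} for all integers $k\ge6$.

\noindent{\bf Step 3}: We express $\partial_k^2J$ through moments. Let $y=e^{2x}-1$. Then $(1-v)/J_k(v)$ and $v/J_k(v)$ are the integrals of $\sqrt b\,e^{kx-by/2}$ over $x>0$ and $x<0$, respectively. Let $\Ex_+$ and $\Ex_-$ be the corresponding normalized expectations. Differentiate in $k$ at fixed $v$. The logarithmic derivative of the integrand is $-\xi/\beta$, where $\xi=by-1-\beta x$. At our critical point, therefore, $\Ex_\pm\xi=0$.

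Let $\Ex$ be the convex combination of $\Ex_\pm$ with $\Ex x=0$. Then $\Ex[by]=1$. The second logarithmic derivative of the integrand is $-2/\beta^2$ plus a multiple of $by-1$, so
\begin{equation}\label{e:Jkk}
\frac{\partial_k^2J}{J}=\frac{2-\Ex\xi^2}{\beta^2}.
\end{equation}
The density $\varrho$ of $\Ex$ equals $c_\pm e^{kx-by/2}$ on $\pm x>0$. Integration by parts gives
\begin{equation}\label{e:stein}
\Ex[(by+d)\phi]=\Ex\phi'+(1+d)\phi(0),
\end{equation}
where the choice $\phi=1$ identifies $c_+-c_-=1+d>0$. For $x>0$, the function $\log(\varrho(x)/\varrho(-x))$ is concave and initially positive, so it changes sign once. Since $\Ex x=0$, it follows that
\begin{equation}\label{e:skew}
\Ex f\le0\quad\text{if $f$ is odd and $f(x)/x$ is non-decreasing on }(0,\infty).
\end{equation}

Let $g(x)=x\coth x-1=\sum_{j\ge1}2x^2/(x^2+\pi^2j^2)$. Then
\[
2x/y=1-x+g,\qquad(xg)'=x^2-g^2,\qquad g''=2g/\sinh^2x .
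\]
Write $g=G(x^2)$. The series shows that $G'$ is decreasing and log-convex, with $G'(0)=\frac13$ and $G''(0)=-\frac2{45}$. Hence $g\le x^2/3$, $xg'\le2g$ and $G''\ge-\frac2{15}G'$. It follows that
\[
(g^2\coth x)'=g\,(2-3g/\sinh^2x)\ge g,
\]
and that \eqref{e:skew} applies to each of the functions
\begin{equation}\label{e:five}
-g',\qquad g'+\tfrac4{15}xg,\qquad(g^2)',\qquad\tfrac43xg-(g^2)',\qquad g^2\coth x .
\end{equation}
Set
\begin{gather*}
S=\Ex x^2,\qquad e_1=\Ex g,\qquad e_2=\Ex g^2,\qquad\tau=-\Ex[xg],\\
\tau_1=-\Ex(g^2)',\qquad\tau_2=-\Ex[g^2\coth x],\qquad D=e_2-d\tau .
\end{gather*}
Taking $\phi=2x/y$, $2x^2/y$, $2xg/y$ and $2g^2/y$ in \eqref{e:stein} gives, in that order,
\begin{align}
de_1&=\Ex g',\label{e:i1}\\
MS&=1-D,\label{e:i2}\\
(M+1)\tau&=S-(1-d)e_2+\tau_1,\label{e:i3}\\
(M+1)e_2&=\Ex(g^2\coth x)'+\tau_1+d\tau_2 .\label{e:i4}
\end{align}
By \eqref{e:five} and \eqref{e:i1},
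\begin{equation}\label{e:signs}
0\le de_1\le\tfrac4{15}\tau,\qquad0\le\tau_1\le\tfrac43\tau,\qquad\tau_2\ge0 .
\end{equation}
In particular $d\ge0$. Taking $\phi=x$ and $\phi=y$ gives $\Ex[x\,by]=1$ and $\Ex(by-1)^2=M+2$. So \eqref{e:Jkk} and \eqref{e:i2} yield
\begin{equation}\label{e:final}
\frac{\partial_k^2J}{J}=\frac{D-(1-M/\beta)^2}{M}.
\end{equation}

\noindent{\bf Step 4}: We bound $1-M/\beta$ and $d$. Integrate by parts on $x>0$ only, with $\phi=2x/y-1$, and use $\Ex_+\xi=0$. This gives
\[
(M+1-\beta)\,\Ex_+x=\Ex_+[g'-dg]\le\tfrac23\Ex_+x .
\]
So $\beta\ge M+\frac13$. Next, with $t=(1+d)/M$, the equation $u'=0$ reads $M/\beta=(\operatorname{artanh}t-\delta_k/2)/t$. By \eqref{e:delta},
\[
\frac1{3M+1}\le1-\frac M\beta\le\frac1{12(k-1)^2t}-\frac{t^2}3 .
\]
Since $k\ge5$, this forces $t<1/4$, and so $M=2(k-1)/(1-t)<\frac83(k-1)$. It also gives $1+d\le M(3M+1)/(12(k-1)^2)<2$. Thus
\[
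0\le d<1,\qquad0<1-\frac M\beta\le\varepsilon_k:=\frac{2k-1}{12(k-1)^2}.
\]

\noindent{\bf Step 5}: By \eqref{e:final}, it remains to show that $D>\varepsilon_k^2$. Suppose not. Then $D\le\varepsilon_5^2<0.0022$. By \eqref{e:i2}, $S\ge0.997/M$ and $D\le0.023S$. By \eqref{e:i3} and \eqref{e:signs}, $\tau\le S/(M-\frac13)\le0.116S$. Since $x^2=(xg)'+g^2\le3g+g^2$,
\[
3e_1\ge S-D-d\tau\ge(0.977-0.116d)S .
\]
Together with $de_1\le\frac4{15}\tau\le0.031S$, this gives $d\le0.1$ and $e_1\ge0.32S$. Subtracting $d$ times \eqref{e:i3} from \eqref{e:i4}, we get
\[
(M+1)D\ge e_1-dS+(1-d)(\tau_1+de_2)+d\tau_2\ge0.22S .
\]
Therefore
\[
D\ge\frac{0.219}{(2k-0.9)(2k+0.1)}>\varepsilon_k^2 .
\]
The last inequality holds at $k=5$, where it reads $0.00238\ldots>0.00219\ldots$, and it persists because $(2k-0.9)(2k+0.1)\varepsilon_k^2$ is decreasing. This contradiction proves \eqref{e:claims}, and with it Lemma \ref{l:order}. \qed

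\end{document}
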